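\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[theo]{Example}

\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\im}{Im}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\d{\partial}
\def\eps{\varepsilon}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\sA{\mathsf{A}}
\def\sB{\mathsf{B}}
\def\su{\mathsf{u}}
\def\sv{\mathsf{b}}

\begin{document}

\begin{frontmatter}

\title{{\bf Computing $b$-functions and their Stratifications\\
in Time Polynomial in the B\'ezout Number}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a Monte Carlo algorithm that computes the Bernstein-Sato polynomial of
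any polynomial of degree $d\geq 2$ in $n$ variables in time polynomial in $d^n$
and in the bit size of the coefficients. No assumption is made on the
singularities. The bound is optimal up to the constant in the exponent, because
the output can have degree $d^{\Omega(n)}$. The same bound holds for local
$b$-functions and for a description, by rank conditions, of the stratification
that they define. It also holds for Bernstein-Sato polynomials of varieties,
with polynomial dependence on the number of equations. The algorithms compute
neither a Gr\"obner basis, nor the annihilator of $f^s$, nor the operator in the
functional equation. They read all roots and multiplicities off one explicit
system of $(2d)^n$ linear ordinary differential equations.
\end{abstract}

\begin{keyword}
Singularities \sep $D$-modules \sep Bernstein-Sato polynomials \sep complexity.

\MSC 14F10 \sep 16S32 \sep 68W30 \sep 32S40.
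\end{keyword}

\end{frontmatter}

\section{Introduction}\label{intro}

In what follows $k$ is a field of characteristic zero and
$D=k\langle z_1,\ldots,z_N,\d_1,\ldots,\d_N\rangle$ is the Weyl algebra, in which
$[\d_i,z_j]=\delta_{ij}$. We write $D[s]=D\otimes_k k[s]$. For a non-constant
$F\in k[z]$, the ring $D[s]$ acts on $k[z,s,\frac1F]\cdot F^s$ by the usual rules
of differentiation.

\begin{theo}[Bernstein \cite{Ber72}]
There are a non-zero $b(s)\in k[s]$ and an operator $U(s)\in D[s]$ with
$U(s)F^{s+1}=b(s)F^s$.
\end{theo}

The monic generator $b_F(s)$ of the ideal of these polynomials is the
\textbf{Bernstein-Sato polynomial}, or \textbf{$b$-function}, of $F$. Allowing
denominators in $U(s)$ that do not vanish at a point $p\in\C^N$ gives the
\textbf{local $b$-function} $b_{F,p}(s)$. We denote by $m_\alpha$ and
$m_\alpha(p)$ the multiplicities of $s+\alpha$ in $b_F(s)$ and in $b_{F,p}(s)$.

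To treat hypersurfaces and varieties together, we split the variables as
$z=(x_1,\ldots,x_n,y_1,\ldots,y_r)$, with $N=n+r$, and take
\begin{equation}\label{shape}
F=f_0(x)+y_1f_1(x)+\cdots+y_rf_r(x),\qquad \deg f_j\leq d,
\end{equation}
where $n,d\geq1$ and $r\geq 0$. For $r=0$ this is an arbitrary polynomial of
degree at most $d$. Costs are measured in terms of
\[
\sigma=(r+1)(2d)^n,
\]
and all implied constants are absolute. The main result is the following.

\begin{theo}\label{main}
Let $F$ be as in \eqref{shape}, with integer coefficients of at most $h$ bits,
and let $\eta\geq1$. Each of the following can be computed with
$(\sigma h\eta)^{O(1)}$ bit operations, by a Monte Carlo algorithm whose error
probability is at most $2^{-\eta}$.
\begin{enumerate}
\item The global $b$-function $b_F(s)$.
\item The local $b$-function $b_{F,p}(s)$ at a given point $p\in\Q^N$ whose
coordinates have at most $h$ bits.
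\item The stratification by local $b$-functions, in the following form: a finite
set $S\subset\Q$ containing the roots of $b_F(-s)$ and, for each $\alpha\in S$
and $0\leq i\leq N$, matrices $\sB_0,\ldots,\sB_N$ and columns
$\sv_0,\ldots,\sv_N$ over $\Q[p_1,\ldots,p_N]$, given by a straight-line program,
such that for all $p\in\C^N$ simultaneously
\[
m_\alpha(p)\leq i\iff
\max_j\rk\sB_j(p)=\max_j\rk\big(\sB_j(p)\mid\sv_j(p)\big).
\]
\end{enumerate}
\end{theo}

For $d\geq n^2$, and also for fixed $n$, this is polynomial time in the size of
the dense input. The worst-case bounds that we know from the literature are those
for Gr\"obner bases in rings of differential operators, and they are doubly
exponential in the number of variables \cite{GHU05,AL09,CG09}; see Leykin's
appendix to \cite{Wal15}.

Section~\ref{onevar} turns $D[s]F^s$ into a lattice in a differential system in
one variable. Section~\ref{roots} derives a rank test for roots and
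multiplicities, and proves the first part of Theorem~\ref{main}.
Sections~\ref{local} and~\ref{strat} prove the other two parts.
Section~\ref{apps} deals with varieties, with integral roots and with the
optimality of the bound.

\section{Reduction to One Variable}\label{onevar}

The first general algorithm for $b_F(s)$ is due to Oaku \cite{Oak97}. Local
$b$-functions and their stratification were also treated in \cite{Nak09,NN10},
and varieties in \cite{ALM09,BL10}. Levandovskyy and Mart\'in-Morales \cite{LM12}
proposed to obtain $b_F(s)$ by listing candidate roots and testing them one at a
time. We keep this plan. Their test is a Gr\"obner basis computation that starts
from the annihilator of $F^s$, and it has to be replaced. Searching for $U(s)$ by
linear algebra would not give Theorem~\ref{main} either, since a general operator
of degree $d^n$ has $d^{\Omega(n^2)}$ coefficients.

Two earlier ideas guide the construction. For an isolated singularity, Malgrange
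\cite{Mal75} described the reduced $b$-function by a lattice in the Gauss-Manin
system, and Schulze's algorithm \cite{Sch04} works with this lattice. In creative
telescoping, Bostan, Lairez and Salvy \cite{BLS13} reached the cost $d^{O(n)}$ by
combining Griffiths-Dwork reduction with a deformation to a smooth hypersurface,
without ever computing certificates. We construct a lattice for arbitrary
singularities, in the de Rham cohomology twisted by $\exp(\lambda F+q)$, where
$q$ contains a Fermat polynomial of higher degree. The passage from $\lambda$ to
$s$ is an algebraic Mellin transform, as in \cite{LS91}.

We use the following classical facts. Put $Q=D[s]F^s/D[s]F^{s+1}$.

\begin{theo}\label{facts}
Let $F\in\C[z_1,\ldots,z_N]$ be non-constant.
\begin{enumerate}
\item The roots of $b_F(s)$ are rational, lie in $[-N,0)$ and have multiplicity
at most $N$ \textup{\cite{Kas76,Sai94}}.
\item The numbers $\exp(2\pi\sqrt{-1}\,\beta)$ with $b_F(\beta)=0$ are exactly the
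eigenvalues of the monodromy on the cohomology of the Milnor fibres at the points
of $F=0$ \textup{\cite{Mal83,Kas83}}.
\item The $D$-module $Q$ is regular holonomic. Indeed, it is an iterated extension
of subquotients of the graded pieces of the $V$-filtration along $F$, and these
are regular holonomic \textup{\cite{Kas83}}.
\end{enumerate}
\end{theo}

Since $b_F(s)$ does not change under field extensions, the first statement holds
over any $k$. We write $Q_\alpha$ for the localization of $Q$ at the prime
$(s+\alpha)$ of $k[s]$. The following integers are fixed for the rest of the
paper. All of them are $\sigma^{O(1)}$.
\begin{gather*}
\mu=(2d)^n,\qquad a=4d(n+1),\qquad \rho=a\mu,\qquad R=N\rho,\\
E=(2d+1)R,\qquad L=(2d+1)E+a,\qquad \nu=\mu(L+\rho+a+1).
\end{gather*}

\subsection{A faithful localization}

Let $e_1,\ldots,e_N$ be central indeterminates and set
\[
P_i=\d_i+e_iz_i+z_i^{2d}\quad(i\leq n),\qquad\quad P_i=\d_i+e_iz_i\quad(i>n).
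\]
These operators commute with each other and $[P_i,z_j]=\delta_{ij}$. Together
with the $z_i$ they generate $D[e]$ over $k[e]$. Take further central
indeterminates $\ell_{ji}$, for $1\leq j\leq R$ and $1\leq i\leq N$, and consider
the fields of rational functions $K_0=k(e,P)$ and $K=K_0(\ell)$. For a $D$-module
$M$ we define
\[
\cH_0(M)=K_0\otimes_{k[e,P]}M[e],\qquad \cH(M)=K\otimes_{K_0}\cH_0(M).
\]
Both functors are exact. The variables $z_i$ still act on these spaces, by
\begin{equation}\label{leibniz}
z_i(\varphi v)=\varphi\,z_iv-\frac{\d\varphi}{\d P_i}\,v\qquad(\varphi\in K).
\end{equation}
The next lemma says that nothing is lost. Its first step is a variant of an
argument of Joseph \cite{Jos77}.

\begin{lemma}\label{faithful}
The map $M\to\cH(M)$ is injective for every $D$-module $M$.
\end{lemma}

\begin{proof}
Consider a Weyl algebra with canonical pairs $X_i,Y_i$, $1\leq i\leq N$. Call
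\emph{selection} a tuple $C$ with $C_i\in\{X_i,Y_i\}$. We claim that a non-zero
module $M'$ cannot be $k[C]$-torsion for every selection $C$. This is clear for
$N=0$. If $v\in M'$ is killed by a non-zero polynomial in $X_N$ and by one in
$Y_N$, then $k\langle X_N,Y_N\rangle v$ has finite dimension, as one sees on the
associated graded module. The trace of $[X_N,Y_N]=1$ then gives $v=0$. Hence
$k(C_N)\otimes_{k[C_N]}M'\neq0$ for some $C_N\in\{X_N,Y_N\}$. The claim follows
by induction, applied to the first $N-1$ pairs over the field $k(C_N)$.

Now let $u\in M$ vanish in $\cH(M)$. Then $\varphi(e,P)u=0$ in $M[e]$ for a
non-zero polynomial $\varphi$, and $e$ may be specialized in this identity.
Choose $e^0\in k^N$ such that $\varphi(e^0+\iota,\cdot\,)\neq0$ for all
$\iota\in\{0,1\}^N$. The operators $X_i=P_i|_{e=e^0}$ and $Y_i=X_i+z_i$ form
canonical pairs generating $D$. The $2^N$ specializations show that $u$ is
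$k[C]$-torsion for every selection $C$. The $k[C]$-torsion elements form a
submodule, because $\psi(C)v=0$ implies $\psi(C)^2X_iv=\psi(C)^2Y_iv=0$. So the
claim gives $Du=0$.
\end{proof}

There are too many monomials of degree at most $E$ to list them. We use instead
\[
g_0=1,\qquad g_j=(1+\ell_{j1}z_1+\cdots+\ell_{jN}z_N)^E\quad(1\leq j\leq R).
\]

\begin{lemma}\label{span}
\begin{enumerate}
\item If $M=Du$ and $\dim_{K_0}\cH_0(M)\leq E$, then $\cH_0(M)$ is spanned by
the elements $z^\gamma u$ with $|\gamma|\leq E$.
\item Let $K_0[z]_{\leq E}\to W$ be a surjection of $K_0$-vector spaces with
$\dim W\leq R$. Then the images of $g_1,\ldots,g_R$ span $K\otimes_{K_0}W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U_m$ be the span of the $z^\gamma u$ with $|\gamma|\leq m$. By
\eqref{leibniz}, $z_iU_m\subseteq U_{m+1}$. For some $m\leq E$ we have
$U_m=U_{m+1}$. Then $U_m$ is stable under the $z_i$ and the $P_i$, so it is the
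whole space.

The powers $(1+c\cdot z)^E$ with $c\in\Q^N$ span $K_0[z]_{\leq E}$, so $\dim W$
of them map to a basis of $W$. The corresponding determinant is therefore a
non-zero polynomial in $\ell$.
\end{proof}

\subsection{The differential system}

Let $B=k[z,\lambda]\,\delta$ be the $D[s]$-module with
\[
\d_i(g\delta)=\Big(\frac{\d g}{\d z_i}+\lambda g\frac{\d F}{\d z_i}\Big)\delta,
\qquad
s(g\delta)=\Big(\lambda\frac{\d g}{\d\lambda}+\lambda Fg\Big)\delta .
\]
The symbol $\delta$ stands for $\exp(\lambda F)$. Multiplication by $\lambda$
commutes with $D$, and $s\lambda=\lambda(s+1)$. For $g\in k[z]$, the assignment
\[
g\lambda^m\delta\longmapsto s(s-1)\cdots(s-m+1)\,gF^{s-m}
\]
is $D[s]$-linear, by direct calculation. It is injective because the falling
factorials are linearly independent over $k(z)$. Therefore $Q=B_0/B_1$, where
$B_0=D[s]\delta$ and $B_1=D[s]F\delta$.

Give each $x_i$ the weight $2$ and each $y_j$ the weight $2d+1$.

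\begin{prop}\label{free}
The module $k(e)\otimes_kB$ is free over $k(e)[P,\lambda]$, with basis formed by
the $\mu$ elements $x^\gamma\delta$, $0\leq\gamma_i<2d$. If $g\in k[z]$ has weight
at most $w$, then the coordinates of $g\delta$ have degree at most $w$ in
$\lambda$.
\end{prop}

\begin{proof}
For a monomial $g$ in $z$ we have
\begin{equation}\label{rules}
\begin{aligned}
z_i^{2d}g\,\delta&=P_i(g\delta)-\Big(\frac{\d g}{\d z_i}+e_iz_ig
 +\lambda g\frac{\d F}{\d z_i}\Big)\delta &&(i\leq n),\\
e_iz_ig\,\delta&=P_i(g\delta)-\Big(\frac{\d g}{\d z_i}
 +\lambda g\frac{\d F}{\d z_i}\Big)\delta &&(i>n).
\end{aligned}
\end{equation}
The weight of $\d F/\d z_i$ is at most $4d-1$ for $i\leq n$, and at most $2d$ for
$i>n$. So in both lines the large bracket has smaller weight than the left-hand
side. It follows that $P^\beta x^\gamma\delta$ is a non-zero scalar multiple of
$\prod_i x_i^{2d\beta_i+\gamma_i}\prod_jy_j^{\beta_{n+j}}\delta$, plus terms of
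smaller weight. Each monomial in $z$ occurs exactly once in this way, so the
$P^\beta x^\gamma\delta$ are a basis over $k(e)[\lambda]$. The degree bound
follows from \eqref{rules} by induction on the weight.
\end{proof}

Thus $H=\cH(B)$ is the space $K[\lambda]^\mu$. Let $H_m$ be its subspace of
vectors of degree at most $m$. The weight of $Fx^\gamma$ is at most
$4d+1+2n(2d-1)<a$. Hence $s$ acts on $H$ as a differential operator
\begin{equation}\label{T}
T=\lambda\frac{\mathrm d}{\mathrm d\lambda}+A_1\lambda+\cdots+A_a\lambda^a,
\qquad A_j\in K^{\mu\times\mu}.
\end{equation}
The columns of $\sum_j A_j\lambda^{j-1}$ are the coordinates of the elements
$Fx^\gamma\delta$.

\begin{ex}
Let $F=x$, so that $P=\d+ex+x^2$. The basis is $\delta,x\delta$, and
$x^2\delta=(P-\lambda)\delta-ex\delta$. Therefore
\[
T=\lambda\frac{\mathrm d}{\mathrm d\lambda}
+\lambda\begin{pmatrix}0&P-\lambda\\1&-e\end{pmatrix}.
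\]
The factor $s+1$ of $b_F(s)$ appears as the $K$-linear relation
$(T+1)\delta=P\cdot x\delta-e\cdot x^2\delta-x^3\delta$, whose right-hand side
lies in $\cH(B_1)$.
\end{ex}

\subsection{Lattices}

The leading matrix in \eqref{T} is usually singular, so $T$ can lower degrees.
The next lemma limits the loss. It is in the spirit of Abramov's eliminations
for systems of recurrences \cite{Abr99}.

\begin{lemma}\label{window}
Let $s$ be an indeterminate and $0\neq v\in K(s)[\lambda]^\mu$. Then
$(T-s)v\neq0$ and $\deg v\leq\deg\big((T-s)v\big)+\rho$.
\end{lemma}

\begin{proof}
For a Laurent polynomial $v=\sum v_j\lambda^j$, the coefficient of $\lambda^j$ in
$(T-s)v$ is
\begin{equation}\label{rec}
(j-s)v_j+A_1v_{j-1}+\cdots+A_av_{j-a}.
\end{equation}
If $\deg v\leq m$, the coefficients of $(T-s)v$ in degrees $m+a,\ldots,m+a-t+1$
depend only on $v_m,\ldots,v_{m-t+1}$. Let $\Phi_{m,t}$ be the resulting square
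matrix of size $t\mu$. For $t>a$, its rows and columns in degrees
$m,\ldots,m+a-t+1$ form a block triangular submatrix with diagonal blocks
$(j-s)I$. Hence $\dim\ker\Phi_{m,t}\leq a\mu=\rho$ for every $t$.

Let $c_t$ be the dimension of the space of top coefficients $v_m$ of the elements
of $\ker\Phi_{m,t}$. It does not depend on $m$, because changing $m$ amounts to
translating $s$. It does not increase with $t$. The elements of $\ker\Phi_{m,t}$
with $v_m=0$ form $\ker\Phi_{m-1,t-1}$. Consequently
\[
tc_t\leq c_1+\cdots+c_t=\dim\ker\Phi_{m,t}\leq\rho,
\]
and $c_{\rho+1}=0$. So if $\deg v=m$, then $(T-s)v$ has a non-zero coefficient in
degree at least $m+a-\rho$.
\end{proof}

For $\alpha\in\Q_{>0}$ put $\cO_\alpha=K[s]_{(s+\alpha)}$. Localizing the
$K[s]$-modules $\cH(B_1)\subseteq\cH(B_0)\subseteq H$ gives $\cO_\alpha$-modules
$\Lambda_1\subseteq\Lambda_0\subseteq\Lambda$, with
$\Lambda_0/\Lambda_1=\cH(Q_\alpha)$. By Proposition~\ref{free}, the vectors
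$g_j\delta$ and $g_jF\delta$ lie in $H_L$.

\begin{prop}\label{lattice}
The $\cO_\alpha$-module $\Lambda$ is free of rank at most $\rho$. The submodule
$\Lambda_1$ is generated by $g_1F\delta,\ldots,g_RF\delta$, and
$\dim_K\cH(Q_\alpha)\leq R$.
\end{prop}

\begin{proof}
As a $K[s]$-module, $H$ is the cokernel of $T-s$ on $K[s][\lambda]^\mu$. The
operator $T-s$ is injective and raises degrees by at most $a$. So the image of
$H_m$ in $K(s)\otimes_{K[s]}H$ spans a space of dimension at most $a\mu$, for
every $m$. Thus $H$ has rank at most $\rho$.

Since the rank is finite, there are $m$ and $0\neq\psi\in K[s]$ with
$\psi(s)\lambda^{m+1}K^\mu\subseteq K[s]H_m$. Multiplying by $\lambda^j$ gives
\[
\psi(s-j)\lambda^{m+j+1}K^\mu\subseteq K[s]H_{m+j}.
\]
For large $j$, the polynomial $\psi(s-j)$ is a unit of $\cO_\alpha$. Hence
$\Lambda$ is finitely generated. The operator $T+\alpha$ is injective on $H$, as
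\eqref{rec} shows for the term of lowest degree. Therefore $\Lambda$ has no
torsion and is free. So are $\Lambda_0$ and $\Lambda_1$.

The space $\Lambda_1/(s+\alpha)\Lambda_1=\cH(B_1/(s+\alpha)B_1)$ has dimension at
most $\rho$, and the $D$-module $B_1/(s+\alpha)B_1$ is generated by $F\delta$.
By Lemma~\ref{span} the $g_jF\delta$ span this space, and by Nakayama's lemma
they generate $\Lambda_1$. Finally, $(s+\alpha)^N$ kills $\Lambda_0/\Lambda_1$ by
Theorem~\ref{facts}~(1), so this quotient has dimension at most $N\rho=R$.
\end{proof}

\section{Checking Roots by Linear Algebra}\label{roots}

Let $\sA(s)$ be the matrix of the map
\[
H_{L+\rho}\oplus K^R\longrightarrow H_{L+\rho+a},\qquad
(v,c)\longmapsto(T-s)v+\sum_{j=1}^Rc_j\cdot g_jF\delta .
\]
It has $\nu$ rows, its entries have degree at most one in $s$, and it does not
depend on $\alpha$. We write $\im_{\cO}A$ for the span of the columns of a matrix
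$A$ over a ring $\cO$.

\begin{theo}\label{pencil}
Let $\alpha\in\Q_{>0}$ and $w\in\cO_\alpha\otimes_KH_L$. The image of $w$ in
$\Lambda$ belongs to $\Lambda_1$ if and only if $w\in\im_{\cO_\alpha}\sA(s)$. In
particular,
\[
m_\alpha=\min\big\{\,i\geq0\ \big|\ (s+\alpha)^i\delta\in\im_{\cO_\alpha}\sA(s)\,\big\}.
\]
\end{theo}

\begin{proof}
By Proposition~\ref{lattice}, the image of $w$ lies in $\Lambda_1$ if and only if
\[
w-\sum_jc_j\cdot g_jF\delta=(T-s)v
\]
for some $c_j\in\cO_\alpha$ and $v\in\cO_\alpha[\lambda]^\mu$. The left-hand side
has degree at most $L$, so $\deg v\leq L+\rho$ by Lemma~\ref{window}. This proves
the equivalence. Next, $m_\alpha\leq i$ means that $(s+\alpha)^iF^s$ vanishes in
$Q_\alpha$. By Lemma~\ref{faithful}, this can be tested in
$\cH(Q_\alpha)=\Lambda_0/\Lambda_1$.
\end{proof}

\subsection{Multiplicities as ranks}

\begin{lemma}\label{trunc}
Let $k'$ be a field and $\cO=k'[t]_{(t)}$. Let $A$ be a matrix over $k'[t]$ with
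$m$ rows and entries of degree at most $\Delta$, and put $\kappa=m\Delta+1$.
\begin{enumerate}
\item A column $w\in k'[t]^m$ of degree at most $\Delta$ lies in $\im_\cO A$ if
and only if it lies in $\im_\cO A+t^\kappa\cO^m$.
\item If $w\in\cO^m\cap\im_{k'(t)}A$, then $t^\kappa w\in\im_\cO A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a basis of $\cO^m$ in which
$\im_\cO A=t^{a_1}\cO\oplus\cdots\oplus t^{a_q}\cO\oplus0$. The sum of the $a_j$
is the least order of a minor of size $q$ of $A$, so it is less than $\kappa$.
This proves (2). It also proves (1) when the last $m-q$ coordinates of $w$ are
zero. Otherwise let $a'$ be the least order of these coordinates. The least order
of a minor of size $q+1$ of $(A\mid w)$ is $a'+\sum a_j$. Hence $a'<\kappa$, and
$w$ lies in neither module.
\end{proof}

Fix $\alpha\in\Q_{>0}$ and $0\leq i\leq N$, and let $u$ be the class of
$(s+\alpha)^iF^s$ in $Q_\alpha$. Expand in powers of $s+\alpha$ and truncate
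modulo $(s+\alpha)^{N\nu+1}$. This turns $\sA(s)$ into a block Toeplitz matrix
$\sA_\alpha$ over $K$, and $(s+\alpha)^ig_j\delta$ into a column $\su_j$ over $K$,
for $0\leq j\leq R$. Theorem~\ref{pencil} and Lemma~\ref{trunc}~(1) give the
following test.

\begin{cor}\label{test}
For $c_0,\ldots,c_R\in K$,
\[
\sum_jc_j\cdot g_ju=0\ \text{ in }\cH(Q_\alpha)\iff
\sum_jc_j\su_j\in\im_K\sA_\alpha .
\]
In particular, $m_\alpha\leq i$ if and only if
$\rk_K\sA_\alpha=\rk_K(\sA_\alpha\mid\su_0)$.
\end{cor}

\subsection{A list of candidates}

\begin{cor}\label{cand}
One has $\deg b_F\leq\nu$. Every root of $b_F(-s)$ belongs to the set $S$ of
rational numbers in $(0,N]$ with denominator at most $2\nu^2$.
\end{cor}

\begin{proof}
By Theorem~\ref{pencil}, the $(s+\alpha)$-primary torsion of the cokernel of
$\sA(s)$ over $K[s]$ has dimension at least $m_\alpha$. The dimension of the whole
torsion is the degree of the greatest common divisor of the minors of size
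$\rk\sA(s)$, which is at most $\nu$. Thus $\sum m_\alpha\leq\nu$.

The monodromy is defined over $\Q$. So if a root has denominator $m$, then by
Theorem~\ref{facts}~(2) every primitive $m$-th root of unity comes from a root of
$b_F(s)$. There are at least $\sqrt{m/2}$ of them, whence $m\leq2\nu^2$.
\end{proof}

\subsection{Building the matrices}

The polynomials $g_j$ are too large to be expanded. We avoid this by letting
their linear factors act along a line in the space of the $P_i$.

\begin{prop}\label{build}
The entries of $A_1,\ldots,A_a$ and the coordinates of all $g_j\delta$ and
$g_jF\delta$ are polynomials over $\Z$ in $e_i^{\pm1}$, $\ell$, $P$ and the
coefficients of $F$. A straight-line program for them can be written down in time
$\sigma^{O(1)}$. All its intermediate results have degree $\sigma^{O(1)}$, and the
absolute values of their coefficients add up to at most $2^{\sigma^{O(1)}}$.
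\end{prop}

\begin{proof}
Fix $j$, write $\ell_j=(\ell_{j1},\ldots,\ell_{jN})$, and replace $P$ by
$P+\tau\ell_j$ in all coordinate vectors. We store these vectors as dense
polynomials in the two variables $\lambda$ and $\tau$.

First compute, by increasing weight, the coordinates of $g\delta$ for all
monomials $g$ of weight at most $a$ and of degree at most one in $y$. Use the
second rule in \eqref{rules} if the monomial involves $y$, and the first rule if
it does not and is not in the basis. The monomials that appear are again of
degree at most one in $y$. Their total number is at most
\[
(r+1)\binom{a/2+n}{n}\leq(r+1)(14d)^n\leq\sigma^4,
\]
and the recursion has depth at most $a$. This yields $A_1,\ldots,A_a$, the
coordinates of $F\delta$, and the matrices $M_i$ whose columns are the
coordinates of the $z_ix^\gamma\delta$.

By \eqref{leibniz}, $z_i$ acts on coordinate vectors as $M_i-\d/\d P_i$. After the
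substitution, $1+\sum_i\ell_{ji}z_i$ therefore acts as
\[
1-\frac{\mathrm d}{\mathrm d\tau}+\sum_i\ell_{ji}M_i(P+\tau\ell_j,\lambda).
\]
Apply this operator $E$ times to the coordinates of $\delta$ and of $F\delta$, and
then set $\tau=0$.

The whole computation has $O(a+E)$ rounds. Each round increases the degrees by
$\sigma^{O(1)}$ and multiplies the bound on the coefficient sums by at most
$2^{\sigma^{O(1)}}$. The assertions follow.
\end{proof}

Write $\xi=(e,\ell,P)$ for the list of all the indeterminates of $K$ over $k$.
There are $\sigma^{O(1)}$ of them.

\begin{algorithm}[H]
\caption{\textsc{pencilBfun} (computes $b_F(s)$)}\label{alg1}
\begin{algorithmic}
\STATE Input: $F$ as in Theorem~\ref{main};\quad $\eta\geq1$;
\STATE Output: $b_F(s)$, with probability at least $1-2^{-\eta}$;\medskip
\STATE choose the entries of $\xi$ at random in $\{1,\ldots,\Gamma\}$;
 \hfill $\triangleright\ \Gamma=2^\eta\sigma^{O(1)}$
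\STATE compute $\sA(s)$ at $\xi$; \hfill $\triangleright$ Proposition~\ref{build}
\FOR{$\alpha\in S$}
\STATE $m_\alpha:=$ least $i<N$ with $\su_0\in\im_\Q\sA_\alpha$, or $N$ if there is none;
\ENDFOR
\RETURN $\prod_{\alpha\in S}(s+\alpha)^{m_\alpha}$;
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{main}~(1)]
\textit{Correctness:} Take $k=\Q$. By Corollaries~\ref{test} and~\ref{cand}, the
output is right whenever the specialization of $\xi$ preserves the ranks of the
$\sigma^{O(1)}$ matrices $\sA_\alpha$ and $(\sA_\alpha\mid\su_0)$. For each of them
choose a non-zero minor of maximal size. After multiplication by a power of
$e_1\cdots e_N$, the product of these minors is a non-zero polynomial in $\xi$ of
degree $\sigma^{O(1)}$. By the Schwartz-Zippel lemma \cite{Schw80}, it vanishes
with probability at most $\sigma^{O(1)}/\Gamma$.

\textit{Complexity:} By Proposition~\ref{build}, the matrices are obtained with
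$(\sigma h\eta)^{O(1)}$ bit operations. Fraction-free Gaussian elimination finds
their ranks within the same bound.
\end{proof}

\section{Local $b$-functions}\label{local}

To localize at $p\in\C^N$ we magnify a neighbourhood of $p$, as in Verdier's
specialization \cite{Ver83}. We apply the previous sections over the field
$k=\C(\eps)$ to
\[
F^\eps(Z)=F(p+\eps Z),
\]
which again has the form \eqref{shape}. The module $Q_\alpha$ of $F^\eps$ is
obtained from that of $F$ by extending scalars to $\C(\eps)$ and setting
\[
Z_i=(z_i-p_i)/\eps,\qquad \d_{Z_i}=\eps\d_i .
\]
In this section $P$, $g_j$ and $\cH$ refer to the variables $Z$. We have
$K=K_1(\eps)$ with $K_1=\C(\xi)$, and we put $\cO=K_1[\eps]_{(\eps)}$.

As before, $u$ is the class of $(s+\alpha)^iF^s$ in $Q_\alpha$. Let $M$ be the
module that it generates over $\C\langle z,\d\rangle$. The inequality
$m_\alpha(p)\leq i$ means that $u$ is killed by a polynomial not vanishing at $p$,
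that is, $p\notin\Supp M$. By Proposition~\ref{lattice}, the $K$-vector space
$G=\cH(\C(\eps)\otimes M)$ has dimension at most $R$.

\begin{theo}\label{loc}
The following conditions are equivalent:
\begin{enumerate}
\item $m_\alpha(p)\leq i$.
\item $u\in\eps\sum_{j=1}^R\cO\,g_ju$ in $G$.
\end{enumerate}
\end{theo}

\begin{proof}
Let $D'=\C\langle Z,\d_Z\rangle$ and $\cM=M[\eps^{\pm1}]$. The operator
\[
\theta=\eps\frac{\d}{\d\eps}+\sum_j(z_j-p_j)\d_j
\]
on $\cM$ commutes with $D'$ and satisfies $[\theta,\eps]=\eps$. With $\eps\d_\eps$
acting as $\theta$, the module $\cM$ is the pull-back of $M$ by
$(Z,\eps)\mapsto p+\eps Z$, localized along $\eps=0$. It is regular holonomic by
Theorem~\ref{facts}~(3).

\medskip\noindent
$2\Longrightarrow1$. Put $\cM_0=D'[\eps]u\subseteq\cM$. The space $G$ is the
localization of $\cM[e,\ell]$ at the non-zero elements of $\C[\xi,\eps]$. Clearing
denominators in (2), we find $\varphi,\varphi'\in\C[\xi,\eps]$ and
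$w\in\cM_0[e,\ell]$ with
\[
\varphi'(\varphi u-\eps w)=0,\qquad \varphi|_{\eps=0}\neq0,\qquad\varphi'\neq0 .
\]
Since $\eps$ is injective on $\cM$, we may assume $\varphi'|_{\eps=0}\neq0$. Then
the class of $u$ in the $D'$-module $\cM_0/\eps\cM_0$ is killed by the non-zero
polynomial $(\varphi'\varphi)|_{\eps=0}$. By Lemma~\ref{faithful}, applied over
$\C$, this class is zero. Thus $u\in\eps D'[\eps]u$.

Consider the Kashiwara-Malgrange filtration $V^\bullet\cM$ along $\eps=0$
\cite{Kas83,Mal83}. It is exhaustive, its terms are $D'[\eps]$-modules, and
$\eps V^\beta\subseteq V^{\beta+1}$ with equality for $\beta>0$. So $u$ belongs to
$\bigcap_\beta V^\beta$. This intersection is a module over $D'[\eps^{\pm1}]$,
hence it is all of $\cM$. Therefore $\operatorname{gr}_V\cM=0$. For a regular
holonomic module, $\bigoplus_{0<\beta\leq1}\operatorname{gr}^\beta_V$ corresponds to
the nearby cycles of the de Rham complex \cite{Kas83,Mal83}. So the nearby cycles
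of $\cM$ along $\eps=0$ vanish.

Suppose that $p\in\Supp M$. Then $\Supp\cM$ contains $\{0\}\times\C^*$. Hence the
perverse sheaf of $\cM$ on $\eps\neq0$ has a simple constituent such that the
closure $Y$ of its support meets $\eps=0$. Near a general point of
$Y\cap\{\eps=0\}$, this constituent is a shifted non-zero local system on
$Y\setminus\{\eps=0\}$. The Milnor fibre of $\eps|_Y$ at that point is a non-empty
disjoint union of contractible sets, as one sees on the normalization of $Y$. So
the constituent has non-zero nearby cycles. This is a contradiction, because the
nearby cycle functor is exact on perverse sheaves \cite[\S10.3]{KS90}.

\medskip\noindent
$1\Longrightarrow2$. The operator $\theta$ extends to a $K_1$-linear connection on
$G$. Let $\overline K_1$ be an algebraic closure of $K_1$ and
$\widehat G=\overline K_1((\eps))\otimes_KG$. The derivations $\d/\d P_j$ extend to
$\overline K_1$. So the $Z_j$ act on $\widehat G$ by \eqref{leibniz}, and they
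commute with $\theta$.

We use three facts on formal connections \cite[Chapter 3]{PS03}. First,
$\widehat G=G^{\rm reg}\oplus G^{\rm irr}$, where the first summand is regular
singular and the second has no non-zero regular singular subquotient. Second, a
regular singular module has a $\theta$-stable lattice $W$ such that no two
eigenvalues of $\theta$ on $W/\eps W$ differ by a non-zero integer. Third, if the
$a_m(\eps)$ are power series, not all zero at $\eps=0$, then the regular part of
the module defined by $\sum a_m\theta^m$ has dimension
$\deg_\theta\sum a_m(0)\theta^m$.

By \eqref{leibniz}, the map $G^{\rm irr}\to\widehat G/G^{\rm irr}$ induced by $Z_j$
is $\overline K_1((\eps))$-linear. It commutes with $\theta$, so it is zero. Hence
$Z_j$ acts on $\widehat G/G^{\rm irr}$. Choose a lattice $W$ in this quotient as in
the second fact, and let $m\geq0$ be minimal with $Z_jW\subseteq\eps^{-m}W$. If
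$m>0$, then $\eps^mZ_j$ induces a non-zero $\overline K_1$-linear endomorphism
$\phi$ of $W/\eps W$ with $\theta\phi=\phi(\theta+m)$. The choice of $W$ excludes
this. Thus $Z_jW\subseteq W$ for all $j$.

Condition (1) gives $u=\eps\,g(\eps,Z)u$ for some $g\in\C[\eps,Z]$. So the image of
$u$ in $\widehat G/G^{\rm irr}$ lies in $\eps^mW$ for every $m$, which means that
$u\in G^{\rm irr}$. Let $\sum_{m\leq R}a_m\theta^m$ be a non-zero operator of
minimal order that kills $u$ in $G$, scaled so that the $a_m$ lie in $\cO$ and not
all in $\eps\cO$. By the third fact, $a_0$ is a unit and $a_m\in\eps\cO$ for
$m>0$. Hence
\[
u\in\eps\sum_{m=1}^R\cO\,\theta^mu .
\]
Since $\theta$ commutes with $D'$, we have
$\theta^mu=(\sum_jZ_j\d_{Z_j})^mu$. Express the $\d_{Z_j}$ in terms of $P$ and $Z$,
and move the $P_j$ to the left. The result has degree at most $(2d+1)m\leq E$ in
$Z$. Thus $u\in\eps W'$, where $W'=\sum_{|\gamma|\leq E}\cO Z^\gamma u$. The
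$\cO$-module $W'$ is free of rank at most $R$, and it comes by base change from
the same construction without the indeterminates $\ell$. By Lemma~\ref{span}~(2),
the $g_ju$ with $j\geq1$ span $W'/\eps W'$. By Nakayama's lemma they generate $W'$.
\end{proof}

\begin{cor}\label{loctest}
For $\alpha\in S$ and $0\leq i\leq N$, there are a matrix $\sB$ and a column $\sv$
over $\Q[p,\xi]$, of size and degree $\sigma^{O(1)}$, such that for every
$p\in\C^N$
\[
m_\alpha(p)\leq i\iff
\rk_{\C(\xi)}\sB(p,\xi)=\rk_{\C(\xi)}\big(\sB(p,\xi)\mid\sv(p,\xi)\big).
\]
A straight-line program for them can be written down in time $(\sigma h)^{O(1)}$.
At a rational point with coordinates of $h'$ bits, they can be evaluated in time
$(\sigma hh')^{O(1)}$.
\end{cor}

\begin{proof}
Form $\sA_\alpha$ and the $\su_j$ for $F^\eps$, whose coefficients are polynomials
of degree at most $d+1$ in $(p,\eps)$. By Proposition~\ref{build}, their entries
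are polynomials in $\eps$ of degree $\sigma^{O(1)}$, with a bound independent of
$p$. By Theorem~\ref{loc} and Corollary~\ref{test}, $m_\alpha(p)\leq i$ if and
only if
\[
\su_0\in\eps\sum_{j=1}^R\cO\su_j+\im_K\sA_\alpha .
\]
By Lemma~\ref{trunc}~(2), for a suitable $\kappa=\sigma^{O(1)}$ this is equivalent
to
\[
\eps^\kappa\su_0\in\im_\cO\big(\eps^{\kappa+1}\su_1\mid\cdots\mid
\eps^{\kappa+1}\su_R\mid\sA_\alpha\big).
\]
By Lemma~\ref{trunc}~(1), the last condition can be tested modulo $\eps^{\kappa'}$
with $\kappa'=\sigma^{O(1)}$. It is then a linear system over $K_1=\C(\xi)$. Let
$\sB$ and $\sv$ be its matrix and its right-hand side, multiplied by a power of
$e_1\cdots e_N$ that clears the denominators. The complexity statements follow by
running the program of Proposition~\ref{build} on dense polynomials in $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}~(2)]
The polynomial $b_{F,p}(s)$ divides $b_F(s)$, so the candidates are again in $S$.
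Run Algorithm~\ref{alg1} with $\sB(p,\xi)$ and $\sv(p,\xi)$ in place of
$\sA_\alpha$ and $\su_0$. The analysis is unchanged.
\end{proof}

\section{The Stratification by Local $b$-functions}\label{strat}

A fixed value of $\xi$ may give wrong ranks at special points $p$. The next lemma,
in the style of Heintz and Schnorr \cite{HS80}, shows that $N+1$ values serve all
points at once.

\begin{lemma}\label{samples}
Let $A(p,\xi)$ be a matrix over $\Q[p,\xi]$ with $m$ rows, whose minors have degree
at most $\Delta\geq1$. Choose the entries of $\xi_0,\ldots,\xi_N$ independently and
uniformly in $\{1,\ldots,\Gamma\}$. With probability at least
$1-m(N+1)\Delta^{N+1}/\Gamma$,
\[
\rk_{\C(\xi)}A(p,\xi)=\max_j\rk A(p,\xi_j)\qquad\text{for all }p\in\C^N .
\]
\end{lemma}

\begin{proof}
Fix $q\leq m$. Let $Y$ be the set of points $p$ at which all minors of size $q$
vanish identically in $\xi$. Let $Y_j\supseteq Y$ be the set of points at which
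they vanish for $\xi=\xi_0,\ldots,\xi_{j-1}$, so that $Y_0=\C^N$. By B\'ezout's
inequality \cite{Hei83}, $Y_j$ has at most $\Delta^N$ irreducible components. On
each component not contained in $Y$, choose a point outside $Y$ and a minor that is
a non-zero polynomial in $\xi$ at that point. With probability at least
$1-\Delta^{N+1}/\Gamma$, none of these polynomials vanishes at $\xi_j$. In that
case $Y_{j+1}\setminus Y$ is empty or has smaller dimension than $Y_j\setminus Y$.
After $N+1$ such steps $Y_{N+1}=Y$. It remains to add the failure probabilities
over $j$ and $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}~(3)]
Apply Lemma~\ref{samples} to the matrices $\sB$ and $(\sB\mid\sv)$ of
Corollary~\ref{loctest}, for all $\alpha\in S$ and $0\leq i\leq N$. The total error
probability is at most $2^{-\eta}$ for some $\Gamma$ with
$\log\Gamma=O(\eta+N\log\sigma)$. Return $S$ together with
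$\sB_j(p)=\sB(p,\xi_j)$ and $\sv_j(p)=\sv(p,\xi_j)$.
\end{proof}

\section{Further Consequences}\label{apps}

\subsection{Varieties}

Let $b_{\mathfrak a}(s)$ be the Bernstein-Sato polynomial of an ideal
$\mathfrak a=\langle f_1,\ldots,f_r\rangle$ with non-zero generators, in the sense
of Budur, Musta\c{t}\u{a} and Saito \cite{BMS06}. Musta\c{t}\u{a}
\cite[Theorem 1.1]{Mus22} proved that on any smooth variety
\[
b_{\mathfrak a}(s)=b_F(s)/(s+1),\qquad F=y_1f_1+\cdots+y_rf_r .
\]

\begin{cor}
Let $f_1,\ldots,f_r\in\Z[x_1,\ldots,x_n]$ have degree at most $d$ and coefficients
of at most $h$ bits. All three parts of Theorem~\ref{main} hold for
$b_{\mathfrak a}(s)$ and its local versions, with cost $(r(2d)^nh\eta)^{O(1)}$.
\end{cor}

\begin{proof}
The global statement is immediate. The closed sets
$\{z\mid m_\alpha(z)>i\}$ attached to $F$ are stable under scaling of $y$. Such a
set misses $U\times\C^r$ for some Zariski neighbourhood $U$ of $p\in\C^n$ if and
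only if it misses $(p,0)$. Hence $b_{\mathfrak a,p}(s)=b_{F,(p,0)}(s)/(s+1)$.
\end{proof}

\subsection{Integral roots and thresholds}

Every invariant that is read off the $b$-function inherits the bound. This applies
to the minimal integral root, which is used in \cite{LM12} for the logarithmic
comparison problem. It applies to the log canonical threshold of an ideal, which is
minus the largest root of $b_{\mathfrak a}(s)$ \cite{BMS06}, and to the minimal
exponent of a hypersurface $f=0$, which is minus the largest root of
$b_f(s)/(s+1)$. By Torrelli \cite{Tor09}, the intersection homology module of a
reduced hypersurface agrees with its local cohomology module at a point $p$ exactly
when $b_{f,p}(s)/(s+1)$ has no integral root. Theorem~\ref{main}~(3) describes the
set of these points.

\subsection{The size of the output}

The following examples show that no algorithm can have cost $d^{o(n)}$.

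\begin{ex}
The coordinates $x_1$ and $u_i=x_{i+1}-x_i^d$ turn the ideal
\[
\mathfrak a=\langle x_2-x_1^d,\ \ldots,\ x_n-x_{n-1}^d,\ x_n^d\rangle
\]
into $\langle u_1,\ldots,u_{n-1},x_1^{d^n}\rangle$. Up to a shift by the
codimension, the Bernstein-Sato polynomial of a scheme does not depend on the
embedding \cite{BMS06}. So $b_{\mathfrak a}(s)$ is a translate of the $b$-function
of $x_1^{d^n}$, and it has $d^n$ distinct roots.
\end{ex}

\begin{ex}
Let $d\geq4$, $m=\lfloor d/2\rfloor$ and
\[
f=(x_2-x_1^m)^2+\cdots+(x_n-x_{n-1}^m)^2+x_n^{2m}.
\]
In the coordinates $x_1$ and $u_i=x_{i+1}-x_i^m$, the germ of $f$ at the origin is
semi-quasi-homogeneous with principal part $\sum u_i^2+x_1^{2m^n}$. It is a
singularity of type $A_{2m^n-1}$. Hence $b_f(s)$ has at least $2m^n-1$ distinct
roots.
\end{ex}

\section{Conclusion and Open Problems}

Global and local $b$-functions, and their stratification, can be computed in time
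polynomial in the B\'ezout number, for hypersurfaces and for varieties. Up to the
constant in the exponent, this is the time needed in the worst case to write down
the answer.

The result has limits. The algorithms are Monte Carlo, and we do not know a
deterministic algorithm with the same bound. They do not produce the operator
$U(s)$. The strata are described by rank conditions, and expanded equations for
them are not computed. We have not tried to minimize the exponent, which is large,
and the method has not been implemented. Finally, it does not cover $b$-functions
of arbitrary holonomic ideals with respect to weights, because
Proposition~\ref{free} depends on the explicit module $B$. It would be useful to
identify the holonomic modules that admit a presentation of this kind.

\end{document}
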